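\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\res}[1]{\left\langle #1\right\rangle}
\newcommand{\proof}{\noindent{\sl Proof.\/}\ }
\newcommand{\finprf}{\unskip\null\hfill$\square$\vskip 0.3cm}

\begin{document}
\title{\sl Crystallization in Gagliardo-Nirenberg inequalities\\ for systems on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\sl
We study the optimal constant in the inequality
\[
\int_\R\rho^p\,dx\le\mathcal C(p)\,N^{\frac{3-p}2}\Big(\sum_{i=1}^N\int_\R|\psi_i'|^2\,dx\Big)^{\frac{p-1}2},\qquad\rho=\sum_{i=1}^N|\psi_i|^2,
\]
for orthonormal functions $\psi_1,\dots,\psi_N$. It is dual to an inequality of Lieb-Thirring type. For $2\le p\le3$ a single function is optimal. For $p<2$ the optimal systems are expected to form a crystal as $N\to\infty$. We prove this for all $p<2$ close enough to $2$. Optimal systems exist for every $N$, and away from their two ends they all converge to the same periodic state, up to translations. This state has one particle per cell, its period is selected by the energy, and it gives the value of $\mathcal C(p)$.
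\end{abstract}

\noindent{\small{\bf MSC (2020).} Primary: 35Q55, 26D15; Secondary: 34L15, 81Q10, 82B21}

\section{Introduction}

For $V\ge0$, let $\lambda_1(V)\le\lambda_2(V)\le\dots$ be the negative eigenvalues of $H_V=-\frac{d^2}{dx^2}-V$ on the line, completed by zeros. The best constant in the Lieb-Thirring inequality
\begin{equation}\label{LT}
\sum_i|\lambda_i(V)|^\gamma\le C_{\rm LT}(\gamma)\int_\R V^{\gamma+\frac12}\,dx
\end{equation}
is now known for every $\gamma\ge1/2$. It is semiclassical for $\gamma\ge3/2$ \cite{LT,AL}, and in particular $C_{\rm LT}(3/2)=3/16$. It is the constant of one bound state for $1/2\le\gamma\le3/2$: see \cite{HLT} for $\gamma=1/2$, \cite{RS} for $\gamma=1$ and \cite{OAI} for the other exponents.

Dolbeault, Felmer, Loss and Paturel \cite{DFLP} showed that such bounds are dual to Gagliardo-Nirenberg inequalities for systems of orthonormal functions. For fermions, the natural inequality of this kind is
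\begin{equation}\label{GN}
\int_\R\rho^p\,dx\le\mathcal C(p)\,N^{\frac{3-p}2}\Big(\sum_{i=1}^N\int_\R|\psi_i'|^2\,dx\Big)^{\frac{p-1}2},\qquad\rho=\sum_{i=1}^N|\psi_i|^2 .
\end{equation}
When $1<p<3$, a scaling shows that finding $\mathcal C(p)$ amounts to finding the infimum of $J(N)/N$, where $g>0$ is fixed and
\[
J(N):=\inf\Big\{\sum_{i=1}^N\int_\R|\psi_i'|^2\,dx-\frac gp\int_\R\rho^p\,dx\;:\;\psi_i\in H^1(\R),\ (\psi_i,\psi_j)_{L^2}=\delta_{ij}\Big\}.
\]
If $2\le p<3$, Inequality \eqref{LT} with $\gamma+\frac12=\frac p{p-1}$ gives $J(N)=NJ(1)$, so that the particles do not bind. The case $p=2$ is in \cite{FGL2}.

For $p<2$ they do bind, and the optimizers have not been identified. Gontier, Lewin and Nazar \cite{GLN} proved that $J(N)$ has a minimizer for all $N$ when $p$ is small enough, and for infinitely many $N$ when $1<p<2$. Their numerical simulations suggest that minimizers always exist and become periodic as $N\to\infty$. This is an instance of the {\sl crystallization conjecture\/} \cite{BL}. Periodic optimizers have also been predicted for some Lieb-Thirring inequalities \cite{FGL2,FGLper}.

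\medskip
We prove crystallization for $p$ close to $2$. A change of $g$ is a dilation, so we may normalize as follows. Let $a=p-1$ and
\[
u(x)=c\,(\cosh ax)^{-1/a},\qquad\|u\|_{L^2}=1,\qquad g=(1+a)\,c^{-2a}.
\]
Then $u$ is the soliton of the one-particle problem, with eigenvalue $-1$. We write $P(x,y)=\sum_i\psi_i(x)\overline{\psi_i(y)}$ for the projection associated with a system.

\begin{thm}\label{Main}
There exists $p_0<2$ such that, for any $p\in(p_0,2)$, there are a number $\ell=(2-p)^{-1/2}+O(1)$ and an even, non-constant, $\ell$-periodic function $\rho_*$ with the following properties.

{\rm(i)} The first band of $H_{V_*}$, $V_*=g\,\rho_*^{p-1}$, is followed by a gap. The spectral projection $P_*$ on this band has density $\rho_*$, and $\int_0^\ell\rho_*\,dx=1$.

{\rm(ii)} For every $N$, $J(N)$ has a minimizer. For any minimizer there are points $x_1<\dots<x_N$ such that
\[
|x_{n+1}-x_n-\ell|\le e^{-\ell/6},\qquad\Big\|\rho-\sum_{n=1}^Nu(\cdot-x_n)^2\Big\|_\infty\le e^{-\ell/6}.
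\]

{\rm(iii)} For any choice of minimizers, $P(x_n+x,x_n+y)$ converges locally uniformly to $P_*(x,y)$ as $n\to\infty$ and $N-n\to\infty$. Moreover, with $\tau_*(x)=\partial_x\partial_yP_*(x,y)|_{y=x}$,
\[
\lim_{N\to\infty}\frac{J(N)}N=\int_0^\ell\Big(\tau_*-\frac gp\,\rho_*^p\Big)dx .
\]
\end{thm}

The periodicity in Theorem~\ref{Main} is exact, although the model has no lattice, no external potential and no prescribed density. Earlier results on periodic quantum ground states in one dimension include those for a lattice model \cite{KL} and for a Thomas-Fermi type model with classical nuclei \cite{BLB}. In the integrable case of a cubic nonlinearity, periodic optimizers are explicit Lam\'e potentials \cite{B,FGLper}. No such formula is available for $p<2$.

The mechanism is a balance of two forces. Two solitons at distance $R$ exert on each other a pressure close to
\[
16\,e^{-2R}\,\big(1-(2-p)\,R^2\big).
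\]
The first term is the repulsion due to orthogonality and the second one is the nonlinear attraction. A minimizer is at zero pressure, and this fixes each distance separately.

\bigskip
Section~\ref{Sec:Proof} contains the proof of Theorem~\ref{Main}. We first deduce from \eqref{LT} with $\gamma=3/2$ that every minimizer is a chain of distant solitons, uniformly in $N$. We then estimate the density of a chain, in the spirit of the Lyapunov-Schmidt reduction of \cite{FW}. The pressure is written in terms of reflection coefficients, as is done for Casimir forces \cite{JR}. Finally a complex dilation, a device which goes back to \cite{AC}, turns these estimates into a uniqueness result for infinite chains. In Section~\ref{Sec:Interp} we determine $\mathcal C(p)$ and the constant in the dual inequality of Lieb-Thirring type.

\section{Proof of Theorem \ref{Main}}\label{Sec:Proof}

\subsection{Notations and first estimates}

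We assume that $\delta:=2-p\le10^{-3}$ is small enough. Constants $C$ do not depend on $\delta$, on $N$ or on the minimizer. Terms $o(1)$ tend to $0$ with $\delta$, with the same uniformity. Let
\[
U:=g\,u^{2a}=(1+a)\,(\cosh ax)^{-2}.
\]
The ground state of $H_U$ is $u$, with eigenvalue $-1$, and the rest of the spectrum lies in $[-\delta^2,\infty)$. For $x\ge0$ we have $u^2=A\,e^{-2x}(1+O(e^{-2ax}))$, where $gA^a=4(1+a)$. All these objects are analytic in $\delta$. At $\delta=0$, $u^2=\frac12\cosh^{-2}$, $g=4$ and $A=2$.

Let $q=p/a$ and $G(v):=\max_{r\ge0}\big(vr-\frac gp\,r^p\big)=\frac1q\,g^{1-q}\,v^q$. By the min-max principle,
\[
J(k)=\inf_{V\ge0}\F_k(V),\qquad\F_k(V):=\sum_{i=1}^k\lambda_i(V)+\int_\R G(V)\,dx .
\]
Placing two systems far apart shows that $J(k+l)\le J(k)+J(l)$. Since $\int G(U)\,dx=\frac23+o(1)$, we also have $J(1)\le-\frac13+o(1)$.

\begin{lemma}\label{Basic}
Consider a minimizer of $J(N)$ and let $V=g\,\rho^a$.

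{\rm(i)} We have $\F_N(V)=J(N)$ and $\lambda_N(V)<-\frac14$, and $P$ is the projection on the first $N$ eigenfunctions of $H_V$. The kernels $\partial_x^j\partial_y^kP$, $0\le j,k\le2$, are bounded by $C$.

{\rm(ii)} Let $I$ be a bounded interval of length at least $2$, and let $\omega(I)$ be the integral of $\rho$ over the points at distance at most $1$ from $\partial I$. There is an integer $0\le k\le N$ such that
\begin{equation}\label{Cut}
\F_k(V\one_I)+\F_{N-k}(V\one_{I^c})\le J(N)+C\,\omega(I).
\end{equation}
In particular $\F_k(V\one_I)\le k\,J(1)+C\,\omega(I)$.
\end{lemma}

\proof We have $J(N)=\sum_i(\psi_i,H_V\psi_i)+\int G(V)\,dx\ge\F_N(V)\ge J(N)$. Hence
\[
\lambda_N(V)=\F_N(V)-\F_{N-1}(V)\le J(N)-J(N-1)\le J(1)<-\tfrac14,
\]
and the $\psi_i$ span the first $N$ eigenfunctions. From now on we take them equal to real eigenfunctions. As $P\le e^{-tH_V}$, we get $\rho\le(4\pi t)^{-1/2}e^{t\|V\|_\infty}$. The choice $t=1/\|V\|_\infty$ gives $\|\rho\|_\infty\le C\|\rho\|_\infty^{a/2}$, so that $\rho\le C$. Then $|\psi_i''|\le C|\psi_i|$ and $\sum_i\psi_i'(x)^2\le C\int_{x-1}^{x+1}\rho$. This proves (i).

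Take a smooth partition $\chi^2+\tilde\chi^2=1$ with bounded derivatives, such that $\chi=\one_I$ at distance at least $1$ from $\partial I$. By the IMS localization formula,
\[
\sum_i(\psi_i,H_V\psi_i)\ge\sum_i\Big[(\chi\psi_i,H_{V\one_I}\chi\psi_i)+(\tilde\chi\psi_i,H_{V\one_{I^c}}\tilde\chi\psi_i)\Big]-C\,\omega(I).
\]
The pairs $(\chi\psi_i,\tilde\chi\psi_i)$ are orthonormal in $L^2\oplus L^2$. The min-max principle for the direct sum of the two operators gives \eqref{Cut}. The last assertion follows from $J(N)-J(N-k)\le k\,J(1)$.
\finprf

A {\sl chain\/} is a finite or bi-infinite increasing sequence of {\sl centers\/} $x_n$, whose {\sl gaps\/} $R_n=x_{n+1}-x_n$ are all at least equal to a large number $R$. We set
\[
u_n=u(\cdot-x_n),\quad U_n=U(\cdot-x_n),\quad\rho^0=\sum_nu_n^2,\quad U^0=\sum_nU_n,\quad d(x)=\min_n|x-x_n|,
\]
and $D\phi=\big(\phi(x_n+1)-\phi(x_n-1)\big)_n$. Note that $C^{-1}e^{-2d}\le\rho^0\le C\,e^{-2d}$.

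If a chain has $M$ centers, $1/R=o(1)$ and $\|V-U^0\|_\infty=o(1)$, then, uniformly in $M$,
\begin{equation}\label{Count}
\lambda_i(V)=-1+o(1)\quad\mbox{for }i\le M,\qquad\lambda_{M+1}(V)=o(1).
\end{equation}
The upper bounds come from disjointly supported truncations of the $u_n$. The lower bounds come from the IMS formula, with a partition of unity which separates the centers and varies on the scale $R$.

\subsection{Minimizers are chains of solitons}

\begin{prop}\label{Chain}
For any minimizer of $J(N)$ there is a chain with exactly $N$ centers such that $1/R=o(1)$, $\|\rho-\rho^0\|_\infty=o(1)$ and $D\rho=0$.
\end{prop}

\proof {\sl Step 1.\/} Consider minimizers along a sequence $\delta\to0$, with arbitrary values of $N$ and arbitrary translations. By Lemma~\ref{Basic}, a subsequence of the kernels converges locally uniformly. We call the result a {\sl limit state\/} and denote it again by $P$, with density $\rho$ and potential $V=4\rho$. A local limit of translates of a limit state is a limit state.

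Suppose that a limit state satisfies
\begin{equation}\label{Spec}
{\rm Spectrum}(H_V)\cap(-\infty,0)\subset\{-1\}.
\end{equation}
Let $f\ge0$ be continuous, equal to $1$ on $(-\infty,-\frac14]$ and to $0$ on $[0,\infty)$. The inequality $0\le P\le f(H_V)$ passes to the limit by strong resolvent convergence. An isolated point of the spectrum is a simple eigenvalue. So either $P=0$, or $\rho=\theta\varphi^2$ with $\theta>0$, where $\varphi\in L^2$ solves $-\varphi''+\varphi=4\theta\varphi^3$. In other words, \eqref{Spec} implies that {\sl $\rho$ is zero or a translate of $\frac12\cosh^{-2}$.}

\smallskip
{\sl Step 2.\/} We show that every limit state satisfies \eqref{Spec}. Fix $I$. The integer $k$ of Lemma~\ref{Basic} stays bounded along the sequence, because $\F_k(V\one_I)$ is bounded from below independently of $k$. With $\lambda_i(V\one_I)=-\kappa_i^2$, we obtain in the limit
\[
-\sum_{i\le k}\kappa_i^2+\frac18\int_IV^2\,dx\le-\frac k3+C\,\omega(I).
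\]
By \eqref{LT} with $\gamma=3/2$, the integral term is at least $\frac23\sum_i\kappa_i^3$. Since $2\kappa^3-3\kappa^2+1=(\kappa-1)^2(2\kappa+1)$, it follows that
\begin{equation}\label{Excess}
\sum_i\min\{(\kappa_i-1)^2,\kappa_i^3\}\le C\,\omega(I).
\end{equation}
The right hand side is bounded uniformly in $I$. Letting $I\uparrow\R$, we find that the negative essential spectrum of $H_V$ is contained in $\{-1\}$.

Let $\tilde V$ be a local limit of $V(\cdot+y_j)$, with $y_j\to+\infty$ or $y_j\to-\infty$. By Weyl's criterion, the spectrum of $H_{\tilde V}$ is contained in the essential spectrum of $H_V$. By Step 1, $\tilde V$ vanishes at infinity. Hence there are intervals $I_j\uparrow\R$ with $\omega(I_j)\to0$. Every point of the spectrum of $H_V$ is a limit of points of the spectra of $H_{V\one_{I_j}}$, so \eqref{Excess} implies \eqref{Spec}.

\smallskip
{\sl Step 3.\/} By Steps 1 and 2, on every interval of a given length, the density of a minimizer is within $o(1)$ of $0$ or of a translate of $u^2$. This provides a chain with $1/R=o(1)$ and $\|\rho-\rho^0\|_\infty=o(1)$. It has a finite number $M$ of centers. By the intermediate value theorem we can move each of them by $o(1)$ so that $D\rho=0$.

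Since $\lambda_N(V)<-\frac14$, \eqref{Count} gives $M\ge N$. Suppose that $M>N$. Choose an interval $I$ centered at $x_1$, whose length tends to infinity slowly enough as $\delta\to0$. Then $\omega(I)=o(1)$ and $\int_IG(V)\,dx=\frac23+o(1)$, and \eqref{Count} applies to $V\one_I$ and to $V\one_{I^c}$, with $1$ and $M-1\ge N$ centers. Thus, for all $0\le k\le N$,
\[
\F_k(V\one_I)\ge\tfrac23-\min\{k,1\}-(k+1)\,o(1),\qquad\F_{N-k}(V\one_{I^c})\ge J(N)+k\,(1-o(1)).
\]
The sum is at least $J(N)+\frac23-o(1)$, which contradicts \eqref{Cut}.
\finprf

\subsection{The density of a chain}\label{Sec:Density}

Let $\alpha=0.99$. The parameter $\kappa$ runs over the circle $|\kappa-1|=1/200$, and $\res f:=\frac1{2\pi i}\oint f\,d\kappa$. Let $\Gamma_V(x,y)$ be the kernel of $(H_V+\kappa^2)^{-1}$ and
\[
\rho_V(x):=\res{2\kappa\,\Gamma_V(x,x)}.
\]
For real $V$ this is the density of the spectral projection enclosed by the contour. By Proposition~\ref{Chain} and \eqref{Count}, a minimizer satisfies $\rho=\rho_V$ with $V=g\,\rho^a$.

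We have $\Gamma_0(x,y)=e^{-\kappa|x-y|}/2\kappa$. Writing $\Gamma_U$ in terms of the Jost solutions of $H_U$, and using $\Gamma_U-\Gamma_0=\Gamma_0\,U\,\Gamma_U$, we get
\begin{equation}\label{OneWell}
|\Gamma_0(x,y)|\le C\,e^{-0.994\,|x-y|},\qquad|(\Gamma_U-\Gamma_0)(x,y)|\le C\,e^{-0.994\,(|x|+|y|)}.
\end{equation}
Since $a>\alpha$, we also have
\begin{equation}\label{Conv}
\int e^{-\alpha|x-t|}\,|U_n(t)|\,e^{-\alpha|t-y|}\,dt\le C\,e^{-\alpha|x-x_n|-\alpha|y-x_n|}.
\end{equation}

\begin{lemma}\label{Green}
There is $\varepsilon_0>0$ with the following property. If $V$ is the sum of any subfamily of the $U_n$ and of a complex function $W$ with $\|W\|_\infty\le\varepsilon_0$, then $|\Gamma_V(x,y)|\le C\,e^{-\alpha|x-y|}$.
\end{lemma}

\proof All sums run over the subfamily. Let $\Gamma^\sharp=\Gamma_0+\sum_n(\Gamma_{U_n}-\Gamma_0)$. By \eqref{OneWell}, $|\Gamma^\sharp(x,y)|\le C\,e^{-0.993|x-y|}$. We have $(H_V+\kappa^2)\,\Gamma^\sharp=1-E$ with
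\[
E=W\,\Gamma^\sharp+\sum_{m\ne n}U_m\,(\Gamma_{U_n}-\Gamma_0).
\]
The submultiplicative norm $\sup_y\int e^{\alpha|x-y|}|E(x,y)|\,dx$ is at most $C(\varepsilon_0+e^{-0.004R})\le\frac12$. So $\Gamma^\sharp\sum_{k\ge0}E^k$ is a right inverse and satisfies the bound. Its transpose is a left inverse.
\finprf

\begin{lemma}\label{Cluster}
If $\|W\|_\infty\le\varepsilon_0$, then
\[
|\rho_{U_n+W}(x)|\le C\,e^{-2\alpha|x-x_n|},\qquad\Big|\rho_{U^0+W}(x)-\sum_n\rho_{U_n+W}(x)\Big|\le C\,e^{-\alpha R-2\alpha\,d(x)}.
\]
\end{lemma}

\proof The kernel $\Gamma_W$ is holomorphic inside the circle, so $\rho_W=0$. By the resolvent identity, Lemma~\ref{Green} and \eqref{Conv}, adding $U_n$ to the potential changes $\Gamma(x,y)$ by at most $C\,e^{-\alpha|x-x_n|-\alpha|y-x_n|}$. This proves the first bound.

It also shows that all the centers, except the two which are closest to $x$, contribute at most $C\,e^{-2\alpha(d(x)+R)}$ to the second expression. If $Y$ and $Z$ are the two remaining wells, then
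\begin{multline*}
\Gamma_{W+Y+Z}-\Gamma_{W+Y}-\Gamma_{W+Z}+\Gamma_W\\
=(\Gamma_{W+Y}-\Gamma_W)\,Z\,\Gamma_{W+Y+Z}+\Gamma_W\,Z\,(\Gamma_{W+Y+Z}-\Gamma_{W+Z}).
\end{multline*}
By \eqref{Conv}, the value of each term at $(x,x)$ is at most $C\,e^{-\alpha(2d(x)+R)}$.
\finprf

For continuous functions we use the norm
\[
\|\phi\|:=\sup_xe^{1.9\,d(x)}\,|\phi(x)|.
\]
Let $K_nW=\frac d{dt}\rho_{U_n+tW}|_{t=0}$. Cauchy's estimates and Lemma~\ref{Cluster} show that, for small $\|W\|_\infty$,
\[
|K_nW|\le C\,\|W\|_\infty\,e^{-2\alpha|x-x_n|},\qquad\Big\|\rho_{U^0+W}-\rho^0-\sum_nK_nW\Big\|\le C\,\big(e^{-\alpha R}+\|W\|_\infty^2\big).
\]
Now let $\rho=\rho^0+\phi\ge0$, with $\|\phi\|$ small, and $V=g\,\rho^a=U^0+W$. We have $|g(\rho^0)^a-U^0|\le C\,e^{-\alpha R}$. For $t\ge0$, we also have $|t^a-1|\le|t-1|$ and $|t^a-1-a(t-1)|\le C|t-1|^{3/2}$. Therefore
\begin{equation}\label{Vbound}
|V|\le C\,e^{-1.89\,d},\qquad|V-g\,(\rho^0)^a|\le C\,\|\phi\|\,e^{-1.89\,d},
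\end{equation}
and, with $\K\phi:=\sum_nK_n\big(g\,a\,(\rho^0)^{a-1}\phi\big)$,
\begin{equation}\label{Linear}
|\K\phi|\le C\,\|\phi\|\,e^{-2\alpha d},\qquad\|\rho_V-\rho^0-\K\phi\|\le C\,\big(e^{-\alpha R}+\|\phi\|^{3/2}\big).
\end{equation}

\begin{lemma}\label{Coercive}
If $\delta$ is small and $R$ is large, then $\|\phi\|\le C\,\big(\|\phi-\K\phi\|+\|D\phi\|_\infty\big)$ for all $\phi$ of finite norm.
\end{lemma}

\proof Otherwise there is a sequence with $\delta\to0$, $R\to\infty$ and $\|\phi\|=1$, along which the right hand side tends to $0$. Since $2\alpha>1.9$, the first bound in \eqref{Linear} shows that the norm of $\phi$ is almost attained at a bounded distance from a center. We translate this center to $0$.

The kernel $\res{2\kappa\,\Gamma_U(x,y)^2}$ of the corresponding $K_n$ converges, is equicontinuous and decays exponentially. So a subsequence of $\phi$ converges locally uniformly to some $\phi\ne0$ with $\phi=K_n(4\phi)$ and $\phi(1)=\phi(-1)$, now for $\delta=0$.

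By first order perturbation theory, $\phi=2uv$, where $v\perp u$ and $(H_U+1)\,v=4\phi\,u+\beta\,u$ for some constant $\beta$. As $4\phi\,u=2Uv$, this reads $(H_{3U}+1)\,v=\beta\,u$. The kernel of $H_{3U}+1$ in $L^2$ is spanned by $u'$. Moreover $(H_{3U}+1)(u+xu')=-2u$ and $(u+xu',u)=\frac12$. Hence $\beta=0$ and $\phi$ is a multiple of $uu'$. The condition $\phi(1)=\phi(-1)$ gives $\phi=0$, a contradiction.
\finprf

\begin{prop}\label{Close}
For a minimizer, $\phi=\rho-\rho^0$ satisfies $\|\phi\|\le C\,e^{-\alpha R}$.
\end{prop}

\proof We know that $\|\phi\|_\infty=o(1)$, and $|\phi|\le C\,e^{-2\alpha d}$ by Lemma~\ref{Cluster}. So $\|\phi\|=o(1)$. Moreover $\|D\phi\|_\infty=\|D\rho^0\|_\infty\le C\,e^{-2R}$. By \eqref{Linear} and Lemma~\ref{Coercive}, $\|\phi\|\le C(e^{-\alpha R}+\|\phi\|^{3/2})$, and the last term is absorbed.
\finprf

\subsection{The pressure}\label{Sec:Pressure}

Let $V$ be as in Lemma~\ref{Green} and let $y$ be far from the centers. Lemma~\ref{Green} also applies to $V^\pm=V\,\one_{\pm(x-y)>0}$. We define the {\sl reflection coefficients\/} and the quantity $T_V$ by
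\[
r_\pm:=2\kappa\,\Gamma_{V^\pm}(y,y)-1,\qquad T_V(y):=-4\res{\frac{\kappa^2\,r_+r_-}{1-r_+r_-}}.
\]
If $|V|\le C\,e^{-1.89\,d}$, the resolvent identity gives
\begin{equation}\label{rbound}
|r_\pm|\le C\,e^{-1.89\,d(y)}.
\end{equation}
Let $\mp m_\pm$ be the logarithmic derivatives at $y$ of the solutions which decay at $\pm\infty$. Then $m_\pm=\kappa\,(1-r_\pm)/(1+r_\pm)$ and $\Gamma_V(y,y)=1/(m_++m_-)$. The one-sided mixed derivative of $\Gamma_V$ at $(y,y)$ is $-m_+m_-/(m_++m_-)$. Hence
\begin{equation}\label{Weyl}
\rho_V(y)=\res{\frac{(1+r_+)(1+r_-)}{1-r_+r_-}},\qquad T_V(y)=\sum_i\big(\psi_i'(y)^2+\lambda_i\,\psi_i(y)^2\big).
\end{equation}
The second formula is for a finite chain and a real $V$, and the sum is over the eigenvalues enclosed by the contour. For $V=g\,\rho^a$ we define the {\sl pressure\/}
\[
\Pi(y):=T_V(y)+\frac gp\,\rho(y)^p .
\]
For a minimizer, the sum in \eqref{Weyl} has derivative $-V\rho'$ on the whole line and vanishes at infinity. So {\sl $\Pi=0$ for a minimizer.}

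\begin{lemma}\label{Refl0}
The coefficient $r^0(L)=2\kappa\,\Gamma_{U\one_{x<L}}(L,L)-1$ satisfies, for large $L$,
\[
r^0(L)=e^{-2\kappa L}\Big(\frac{A_1}{\kappa-1}+S(\kappa)\Big)+\frac{1+a}\kappa\;\frac{e^{-2aL}-e^{-2\kappa L}}{\kappa-a}+O(e^{-3.9L}),
\]
where $S$ is holomorphic inside the circle, $A_1=2+O(\delta)$ and $S(1)=-2+O(\delta)$.
\end{lemma}

\proof By \eqref{Conv}, $|r^0|\le C\,e^{-2\alpha L}$. The Riccati equation for $m_-$ reads
\[
\frac{dr^0}{dL}=-2\kappa\,r^0+\frac{U(L)}{2\kappa}\,(1+r^0)^2=-2\kappa\,r^0+\frac{2(1+a)}\kappa\,e^{-2aL}+O(e^{-3.9L}).
\]
Integration gives the formula, with some function $B(\kappa)$ in place of the parenthesis. Inside the circle $r^0(L)$ has only one pole $\kappa_L$. It is simple and tends to $1$ as $L\to\infty$. Multiplying by $(\kappa-\kappa_L)\,e^{2\kappa L}$, we see that $(\kappa-1)B$ is a uniform limit on the circle of functions which are holomorphic inside.

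The estimates on the circle also hold for small complex $\delta$, so $B$ is analytic in $\delta$. At $\delta=0$ the solution which decays at $-\infty$ is $e^{\kappa x}(\kappa-\tanh x)$. It gives $r^0(L)=\frac{2\,e^{-2L}}{\kappa(\kappa-1)}+O(e^{-4L})$, that is, $B=\frac2{\kappa-1}-\frac2\kappa$.
\finprf

\begin{lemma}\label{Refl}
Let $V=g\,(\rho^0+\phi)^a$ with $\|\phi\|\le e^{-3R/4}$, and let $y=x_n+L$.

{\rm(a)} If $L=R_n/2\le2R$, then
\[
r_-=r^0(L)+\frac{2(1+a)}\kappa\,e^{-2aL}\,b(\kappa)+O(e^{-2L-R/2}),
\]
where $b(\kappa):=\int_0^\infty e^{-2\kappa t}\big[(2\cosh2t)^a-e^{2at}\big]\,dt$.

{\rm(b)} If $R_n>4R$, or if $x_n$ is the last center, the same holds for $R\le L\le3R/2$, with $b$ replaced by $0$.

The mirror statements hold for $r_+$.
\end{lemma}

\proof Take $x_n=0$. By the resolvent identity,
\[
r_--r^0(L)=2\kappa\int_{-\infty}^L\Gamma_{U\one_{x<L}}(L,x)\,(V-U)(x)\,\Gamma_{V^-}(x,L)\,dx .
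\]
For $x\le0$ we have $|V-U|\le C\,e^{-3R/4}+\sum_{k<n}U_k$. For $0\le x\le L$, \eqref{Vbound} gives
\[
V-U=\Delta+O(e^{-3R/4-1.89x}),
\]
with $\Delta=g\,(u^2+u_{n+1}^2)^a-U$ in case (a), and $\Delta=0$ in case (b). Everything except $\Delta$ contributes $O(e^{-3R/4-1.89L})$. This is $O(e^{-2L-R/2})$ since $L\le2R$.

In case (a), let $t=L-x$. Then
\[
\Delta=4(1+a)\,e^{-2aL}\big[(2\cosh2t)^a-e^{2at}\big]\,\big(1+O(e^{-1.89x})\big),
\]
and the bracket is $O(e^{-2t})$. By the resolvent identity and \eqref{Vbound}, both kernels are equal to $e^{-\kappa t}/2\kappa+O(e^{-\alpha t-1.89x})$. So $\Delta$ contributes the stated term, up to $O(e^{-3.8L})$. As $L\ge R/2$, this error is admissible.
\finprf

In case (a) both coefficients have the same main term $r=A_1e^{-2\kappa L}/(\kappa-1)+\beta(\kappa)$, where $\beta$ is holomorphic inside the circle. With $\Lambda:=(e^{2\delta L}-1)/\delta$,
\[
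\beta(1)=e^{-2L}\big[S(1)+(1+a)\,\Lambda+2(1+a)\,b(1)\,(1+\delta\Lambda)\big],\qquad b(1)=\tfrac14+O(\delta).
\]
By \eqref{rbound} and the residue theorem,
\begin{equation}\label{Tvalue}
T_V(y)=-4A_1^2\,(2-4L)\,e^{-4L}-8A_1\,e^{-2L}\,\beta(1)+O(e^{-4L-R/4}).
\end{equation}
Moreover $\frac gp\,\rho(y)^p=\frac gp\,(2A)^p\,e^{-4L}(1+\delta\Lambda)+O(e^{-4L-R/4})$, and $\frac gp(2A)^p=32+O(\delta)$. At $\delta=0$ the constant terms add up to $-32-16\,(-2+1)+32=16$. We have proved the following.

\begin{prop}\label{Pressure}
There are constants $c_0=16+O(\delta)$ and $c_1,\,c_2=32+O(\delta)$ such that, if $\|\phi\|\le e^{-3R/4}$ and $R_n\le4R$, then
\[
e^{2R_n}\,\Pi\Big(\frac{x_n+x_{n+1}}2\Big)=h(R_n)+O(e^{-R/4}),\qquad h(s):=c_0+c_1\,s-c_2\,\frac{e^{\delta s}-1}\delta .
\]
\end{prop}

The function $h$ is concave. For $s\le C\delta^{-1/2}$ it satisfies
\[
h(s)=16\,(1-\delta s^2)+O(\sqrt\delta),\qquad h'(s)=-32\,\delta s+O(\delta).
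\]
So $h$ has a unique positive zero $\ell_0=\delta^{-1/2}+O(1)$. We have $h'\le-\sqrt\delta$ on $[0.9\,\ell_0,1.1\,\ell_0]$, and $|h|\ge2$ on the rest of $[0,\infty)$.

\begin{prop}\label{Gaps}
All the gaps of any minimizer satisfy $|R_n-\ell_0|\le e^{-\ell_0/5}$. Moreover $J(N)<J(k)+J(N-k)$ for $1\le k<N$, and $J(N)$ has a minimizer, for every $N$.
\end{prop}

\proof Consider a minimizer with $N\ge2$, and first take $R=\min_nR_n$. Propositions~\ref{Close} and~\ref{Pressure} give $h(R_n)=O(e^{-R/4})$ whenever $R_n\le4R$. Applied to the smallest gap, this shows that $R\ge0.9\,\ell_0$. Then every gap $R_n\le4R$ is within $e^{-\ell_0/5}$ of $\ell_0$. From now on we take $R=\ell_0-1$, which is admissible for all minimizers. It remains to exclude gaps larger than $4R$.

If $R_n>4R$ and $R\le L\le R_n/2$, let $V^L$ be obtained from $V$ by removing the interval $(x_n+L,x_{n+1}-L)$ and joining the two remaining parts. Let $y$ be the junction and $v_\pm$ the two one-sided values of $V^L$ at $y$. By \eqref{Count}, the contour encloses exactly the first $N$ eigenvalues of $H_{V^L}$.

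By Hadamard's formula, inserting at $y$ a short interval of length $s$, on which the potential is $v$, changes a simple eigenvalue $\lambda$ by $-s\,\big(\psi'(y)^2+(\lambda+v)\,\psi(y)^2\big)+o(s)$. Hence
\[
\frac d{dL}\F_N(V^L)=\sum_\pm\Big[G(v_\pm)-v_\pm\,\rho_{V^L}(y)-T_{V^L}(y)\Big].
\]
For $R\le L\le3R/2$ we use Lemma~\ref{Refl}\,(b), together with \eqref{Weyl} and with \eqref{Tvalue} for $b=0$. They give
\[
v_\pm=(8+o(1))\,e^{-2L},\quad\rho_{V^L}(y)=(4+o(1))\,e^{-2L},\quad T_{V^L}(y)=(-64\,\delta L^2+o(1))\,e^{-4L}.
\]
The derivative is therefore $2\,e^{-4L}\,(64\,\delta L^2-24+o(1))\ge e^{-4L}$, because $\delta L^2\ge1-o(1)$. For $L\ge3R/2$, it is $O(e^{-3.7L})$ by \eqref{Vbound}, \eqref{rbound} and \eqref{Weyl}. Consequently
\begin{equation}\label{Gain}
\F_N(V^R)\le\F_N(V^L)-\tfrac15\,e^{-4R}\qquad\mbox{for }L\ge3R/2 .
\end{equation}
For $L=R_n/2$ we have $V^L=V$, and this contradicts the minimality of $V$.

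For existence we use the following result of \cite{GLN}: {\sl if $1<p<3$ and $J(N)<J(k)+J(N-k)$ for all integers $1\le k<N$, then $J(N)$ has a minimizer.} We argue by induction on $N$. Take the potentials of minimizers of $J(k)$ and of $J(N-k)$. Cut the first one at distance $L$ after its last center and the second one at distance $L$ before its first center, and join them. The proof of \eqref{Gain} applies to this potential $V^L$, and $\F_N(V^L)\to J(k)+J(N-k)$ as $L\to\infty$. This gives the strict inequality.
\finprf

\subsection{Uniqueness of the infinite chain}

We keep $R=\ell_0-1$. A {\sl stationary chain\/} is a bi-infinite chain with $x_0=0$ and $|R_n-\ell_0|\le e^{-\ell_0/5}$, together with a density $\rho=\rho^0+\phi$ such that $\|\phi\|\le C\,e^{-\alpha R}$ and, with $V=g\,\rho^a$,
\[
\rho=\rho_V,\qquad D\rho=0,\qquad\Pi\Big(\frac{x_n+x_{n+1}}2\Big)=0\quad\mbox{for all }n.
\]
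Here $C$ is the constant of Proposition~\ref{Close}.

\begin{prop}\label{Unique}
There is at most one stationary chain.
\end{prop}

\proof Fix a smooth even function $\chi\ge0$, supported in $[-1,1]$, with integral $1$. For $\sigma\in\ell^\infty(\mathbb Z)$ define $X_\sigma$ by
\[
X_\sigma(0)=0,\qquad X_\sigma'(\xi)=1+\sum_n\sigma_n\,\chi\big(\xi-(n+\tfrac12)\ell_0\big).
\]
For small real $\sigma$, the points $x_n=X_\sigma(n\ell_0)$ form the chain with gaps $R_n=\ell_0+\sigma_n$. We regard all functions as functions of $\xi$, and we measure $d$ in this variable, which replaces $\|\cdot\|$ by a uniformly equivalent norm. The operator $D$ then does not depend on $\sigma$. We write $\K_\sigma$ for $\K$ and set
\[
\mathcal N(\sigma,\phi):=\rho_V-\rho^0-\K_\sigma\phi,\qquad Q_n(\sigma,\phi):=e^{2R_n}\,\Pi\Big(\frac{x_n+x_{n+1}}2\Big)-h(R_n).
\]

These quantities extend to {\sl complex\/} $\sigma$ and $\phi$ with
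\begin{equation}\label{Ball}
\|\sigma\|_\infty<\varepsilon_1,\qquad\|\phi\|<e^{-3R/4},
\end{equation}
where $\varepsilon_1$ is small and fixed. To see this, replace the real line by the curve $X_\sigma(\R)$, reading $d/dx$ as $(X_\sigma')^{-1}d/d\xi$ and $dx$ as $X_\sigma'\,d\xi$. The functions $u$ and $U$ and the Jost solutions of $H_U$ are holomorphic in the region $10\,|{\rm Im}\,x|<1+|{\rm Re}\,x|$, with the same exponential behavior as on the line. Moreover
\[
X_\sigma(\xi)-X_\sigma(\xi')=\xi-\xi'+O\big(\varepsilon_1(1+|\xi-\xi'|/R)\big).
\]
Hence \eqref{OneWell} and \eqref{Conv} hold on the curve, with distances measured in $\xi$. The density $\rho^0$ has a small argument and $|\phi/\rho^0|\le C\,e^{-0.69R}$. So $V=g\,(\rho^0+\phi)^a$ is well defined and satisfies \eqref{Vbound}.

The proofs of Lemmas~\ref{Green}, \ref{Cluster}, \ref{Refl0} and~\ref{Refl} use only these bounds, the resolvent identity and the Riccati equation. They remain valid on the curve: the identity $\rho_{U_n}=u_n^2$ persists by analytic continuation, and the integral defining $b$ is brought back to the real axis by Cauchy's theorem. The series of Lemma~\ref{Green} converges uniformly, so all quantities are holomorphic along complex lines in the set \eqref{Ball}. On this set, \eqref{Linear} and Proposition~\ref{Pressure} give
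\[
\|\K_\sigma\|\le C,\qquad\|\mathcal N\|+\|D\rho^0\|_\infty\le C\,e^{-\alpha R},\qquad|Q_n|\le C\,e^{-R/4}.
\]

Let $(\sigma,\phi)$ and $(\sigma',\phi')$ be two stationary chains. They lie in the half-size version of \eqref{Ball}, so Cauchy's estimates apply on the segment which joins them. Let $\eta:=\|\sigma-\sigma'\|_\infty+e^{3R/4}\,\|\phi-\phi'\|$. We have
\[
(1-\K_\sigma)(\phi-\phi')=(\K_\sigma-\K_{\sigma'})\,\phi'+\mathcal N(\sigma,\phi)-\mathcal N(\sigma',\phi'),
\]
and the right hand side has norm at most $C\,e^{-\alpha R}\,\eta$. Since $D\phi=-D\rho^0$ for both chains, $D(\phi-\phi')$ satisfies the same bound. Lemma~\ref{Coercive}, applied to the real chain $\sigma$, gives
\[
e^{3R/4}\,\|\phi-\phi'\|\le C\,e^{-0.24R}\,\eta .
\]
Both pressures vanish, so
\[
\sqrt\delta\,|\sigma_n-\sigma_n'|\le|h(\ell_0+\sigma_n)-h(\ell_0+\sigma_n')|=|Q_n(\sigma,\phi)-Q_n(\sigma',\phi')|\le C\,e^{-R/4}\,\eta .
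\]
As $R=\delta^{-1/2}+O(1)$, these two inequalities give $\eta\le\eta/2$ for small $\delta$. Thus $\eta=0$.
\finprf

\noindent{\sl Proof of Theorem \ref{Main}.\/} Fix $\delta$ small enough. Minimizers exist by Proposition~\ref{Gaps}. Take any sequence of minimizers and of indices with $n\to\infty$ and $N-n\to\infty$, and translate $x_n$ to $0$. By Lemma~\ref{Basic}, along a subsequence the centers converge, and so do the kernels $P$ and $\partial_x\partial_yP$, locally uniformly. By the resolvent identity and Lemma~\ref{Green}, $\Gamma_V$ and $r_\pm$ converge too. By Propositions~\ref{Chain}, \ref{Close} and~\ref{Gaps}, the limit is a stationary chain. By Proposition~\ref{Unique} it does not depend on the sequence, and the whole sequence converges. We call its density $\rho_*$ and its kernel $P_*$.

The translate of this chain by $-x_1$ is stationary, and so is its reflection. By uniqueness, all gaps are equal to a number $\ell$ with $|\ell-\ell_0|\le e^{-\ell_0/5}$, and $\rho_*$ is even and $\ell$-periodic. It is not constant because it is close to $\rho^0$. Statement (ii) follows from Propositions~\ref{Close} and~\ref{Gaps}.

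For a minimizer, $\rho$ and $\sum_i|\psi_i'|^2$ are bounded and decay exponentially outside $[x_1,x_N]$, uniformly in $N$. Summing over the cells and dividing by $N$, we get $\int_0^\ell\rho_*\,dx=1$ and the limit of $J(N)/N$. This proves (iii).

Finally, by \eqref{Count} and strong resolvent convergence, $H_{V_*}$ has no spectrum in $(-\frac34,-\frac14)$, and $P_*$ is its spectral projection on $(-\infty,-\frac12)$. Each band of a periodic operator carries one particle per period. Hence $P_*$ is the projection on the first band, which proves (i).
\finprf

\section{Interpolation inequalities}\label{Sec:Interp}

Let $p\in(p_0,2)$, $q=p/(p-1)$ and $\mu:=\int_0^\ell\big(\frac gp\,\rho_*^p-\tau_*\big)\,dx$. Since $J$ is subadditive, Theorem~\ref{Main} gives $\inf_NJ(N)/N=-\mu<0$. The crystal therefore determines the constants in the following pair of dual inequalities. We state the second one with occupation numbers, as in \cite{DFLP}.

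\begin{corollary}
For any nonnegative $V\in L^q(\R)$, the following optimal inequality holds:
\begin{equation}\label{LTtype}
\sum_i\big(|\lambda_i(V)|-\mu\big)_+\le\frac{g^{1-q}}q\int_\R V^q\,dx .
\end{equation}
For any orthonormal sequence $(\psi_i)$ and any occupation numbers $0\le\nu_i\le1$, with $\rho=\sum_i\nu_i|\psi_i|^2$,
\begin{equation}\label{GNocc}
\int_\R\rho^p\,dx\le\mathcal C(p)\,\Big(\sum_i\nu_i\Big)^{\frac{3-p}2}\Big(\sum_i\nu_i\int_\R|\psi_i'|^2\,dx\Big)^{\frac{p-1}2}.
\end{equation}
The optimal constant, here and in \eqref{GN}, is
\[
\mathcal C(p)=\Big(\int_0^\ell\rho_*^p\,dx\Big)\Big(\int_0^\ell\tau_*\,dx\Big)^{-\frac{p-1}2},
\]
and no finite system achieves equality in \eqref{GN}.
\end{corollary}

\proof Inequality \eqref{LTtype} says that $\F_k(V)\ge-k\mu$ for all $k$. For the potential of a minimizer of $J(N)$, the right hand side grows linearly in $N$, and the two sides differ by at most $J(N)+N\mu=o(N)$. So \eqref{LTtype} is optimal.

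Taking $V=g\,\rho^a$ in \eqref{LTtype} and using the min-max principle, we obtain
\[
\sum_i\nu_i\int_\R|\psi_i'|^2\,dx-\frac gp\int_\R\rho^p\,dx\ge-\mu\sum_i\nu_i .
\]
An optimization over the dilations of the $\psi_i$ gives \eqref{GNocc} with some constant $\mathcal C$.

The same optimization shows that the best constant in \eqref{GN} for a fixed $N$ is $\mathcal C\,\big(|J(N)|/N\mu\big)^{(3-p)/2}$, and that it is achieved by the minimizers of $J(N)$. This number tends to $\mathcal C$ as $N\to\infty$. It is smaller than $\mathcal C$ because $2J(N)>J(2N)\ge-2N\mu$. By Theorem~\ref{Main}, the quotient in \eqref{GN} for these minimizers tends to the stated value.
\finprf

\noindent{\bf Remark. }{\sl Crystallization is expected for all $1<p<2$, and Theorem~\ref{Main} proves it only for $p>p_0$. The value of $p_0$ is not explicit, because Proposition~\ref{Chain} and Lemma~\ref{Coercive} rely on compactness. For smaller $p$ the solitons overlap, the expansion of the pressure is no longer available, and the problem remains open.}

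\end{document}
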